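\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Prescribing the slice knots of an exotic $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

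\begin{abstract}
We construct topologically slice knots $K_1,K_2,\dots$ such that, for every set $I$ of positive integers, some smooth structure on $\R^4$ makes $K_j$ smoothly slice exactly when $j\in I$. Slice knots therefore distinguish continuum many exotic $\R^4$'s, and the families of exotic $\R^4$'s associated to the knots $K_j$ are independent. The knots are connected sums of iterated doubles of the trefoil. The proof combines a blow-up construction with a multiplicative invariant of homology spheres, extracted from the Chern--Simons filtration on Daemi and Scaduto's instanton complex.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\parskip 2pt

\section{Introduction and Motivation}\label{intro}

Manifolds and embeddings are smooth unless stated otherwise. Manifolds are oriented, and codimension zero embeddings preserve orientation. Let $R$ be a $4$-manifold homeomorphic to $\R^4$, and place a knot $K$ in the boundary of a $4$-ball $B\subset R$. We say that $K$ is \bit{slice in} $R$ if it bounds a disk in $R-\interior B$. Equivalently, $R$ contains the \bit{trace} $X(K)$, obtained by attaching a $0$-framed $2$-handle to $B^4$ along $K$. Let $\cR(K)$ be the set of diffeomorphism types of those $R$ in which $K$ is slice.

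The set $\cR(K)$ contains the standard $\R^4$ exactly when $K$ is slice. By work of Freedman and Quinn, it is non-empty exactly when $K$ is topologically slice; see \cite[Section 9.4]{GS}. So every topologically slice knot that is not slice gives rise to exotic $\R^4$'s. A basic question about this construction is how much its output depends on the knot \cite{MO}; see also the problems on large $\R^4$'s in \cite{K3}. How different can the sets $\cR(K)$ be, and how many exotic $\R^4$'s can be told apart by their slice knots? We show that the answer to both questions is as large as possible.

\begin{mainthm*}
There are knots $K_1,K_2,\dots$ of Alexander polynomial $1$ with the following property. For every set $I$ of positive integers, there is a $4$-manifold $R_I$ homeomorphic to $\R^4$ such that $K_j$ is slice in $R_I$ if and only if $j\in I$.
\end{mainthm*}

In particular, no set $\cR(K_j)$ contains another one, or even the intersection of all the others. Also, continuum many different sets of knots occur as the set of slice knots of an exotic $\R^4$. The same methods give an infinite strictly increasing chain of sets $\cR(K)$; see Corollary \ref{chain}.

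Each $K_j$ is a connected sum of many copies of an iterated double of the trefoil. As $j$ grows, so do the number of copies and the depth of the iteration. We must show that the $\R^4$'s built for the earlier knots have too few summands to slice $K_j$, and that the deeper doubles are of no help however many of them are used. Both effects are measured by one invariant, which we define using the filtered instanton theory of Daemi and Scaduto \cite{DS1,DS2}.

\section{Warm-up}\label{warmup}

We begin by placing the trace of a doubled knot inside an exotic $\R^4$, and inside a definite $4$-manifold. For a knot $J$ and $m\geq1$, let $\Wh_m(J)$ be the untwisted Whitehead double of $J$ whose clasp has $2m$ negative crossings. It bounds the plumbing of a $0$-framed annulus with core $J$ and a $(+m)$-framed unknotted annulus, so its Alexander polynomial is $1$. Write
\[
Y(J,m)=S^3_{-1/m}(J),\qquad Y(J,0)=S^3 .
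\]

Think of $X(J)$ as $B^4\cup H$ together with an exterior collar, where $H$ is the $2$-handle. Let $\mu$ be the belt circle of $H$, a meridian of $J$. The doubling pattern is a curve $w$ in the attaching region of $H$. It is unknotted in the $3$-sphere $\partial H$, so it bounds a standard disk $d\subset H$. Then
\[
X'=B^4\cup\nu(d)
\]
is a copy of $X(\Wh_m(J))$ in the interior of $X(J)$.

We use the following form of Freedman's disk embedding theorem \cite[Theorem 5.1A]{FQ}, \cite[Theorem A]{PRT}. Let $\Delta$ be a properly immersed disk in a $4$-manifold with fundamental group $\Z$. Suppose that there is a framed immersed sphere $G$ whose equivariant intersection numbers satisfy $\lambda(\Delta,G)=1$ and $\lambda(G,G)=0$, and whose reduced self-intersection number vanishes. Then there is a locally flat embedded disk with the same framed boundary as $\Delta$ which meets some immersed sphere transversally in a single point.

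\begin{lemma}\label{ball}
For all $J$ and $m\geq 1$, the interior of $X(J)$ has an open subset which is homeomorphic to $\R^4$ and contains $X(\Wh_m(J))$.
\end{lemma}

\begin{proof}
The manifold $V=X(J)-\interior X'$ is the union of the collar $S^3_0(J)\times[0,1]$ and $H-\nu(d)\cong S^1\times B^3$, glued along a neighborhood of $\mu$. The curve $\mu$ normally generates $\pi_1(S^3_0(J))$. It is null-homotopic in $H-\nu(d)$, because $w$ has winding number zero. Hence $\pi_1(V)=\Z$, and the collar maps trivially to $\pi_1(V)$.

Let $\Delta\subset V$ be the union of $\mu\times[0,1]$ and a generic null-homotopy of $\mu$ in $H-\nu(d)$. Add cusps so that $\Delta$ induces the $0$-framing on $\mu$. A capped-off Seifert surface $F$ for $J$, lying in the collar, meets $\Delta$ once. It lifts to the universal cover of $V$, and its lifts are disjoint and have trivial normal bundles. By the Hurewicz theorem, a suitable lift is homologous to the lift of an immersed sphere $G\subset V$ with $\lambda(\Delta,G)=1$ and $\lambda(G,G)=0$. Since $\Z$ has no $2$-torsion, the last equation implies that the reduced self-intersection number of $G$ vanishes. It also implies that the normal Euler number is even, so $G$ can be framed by adding cusps.

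The disk embedding theorem now gives a locally flat disk $\Delta'\subset V$ bounded by the $0$-framed curve $\mu$, with a dual sphere. The topological manifold $X(J)-\nu(\Delta')$ is simply connected because of the dual sphere. It has Euler characteristic $1$, and its boundary is $0$-surgery on $\mu\subset S^3_0(J)$, which is $S^3$. By \cite{Freedman} it is homeomorphic to $B^4$. Its interior contains $X'$.
\end{proof}

Call a compact connected $4$-manifold $W$ a \bit{definite filling} if $H_1(W;\Z)=0$, $b^+(W)=0$, and $\partial W$ is a homology sphere. When $m=1$, a blow-up produces a smooth disk in place of $\Delta'$, at the cost of changing its framing.

\begin{lemma}\label{blowup}
For every knot $J$, the trace $X(\Wh_1(J))$ embeds in the interior of a definite filling $W(J)$ with boundary $Y(J,4)$.
\end{lemma}

\begin{proof}
For $m=1$, the link $w\cup\mu\subset\partial H$ is a Whitehead link. The attaching map of $H$ reverses boundary orientations, so the clasp of $w$ is positive when viewed in $\partial H$. An isotopy exchanges the components of the Whitehead link. Hence $w\cup\mu$ also becomes an unlink when one positive self-crossing of $\mu$ is changed. It follows that $\mu$ bounds an immersed disk in $H-\nu(d)$ with exactly one double point, which is positive. Extend this disk across the collar.

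Blow up the double point. The proper transform is an embedded disk $\wt\Delta\subset X(J)\#\CPbar$ disjoint from $X'$. It meets the exceptional sphere twice with the same sign, so its self-intersection relative to the $0$-framing of $\mu$ is $-4$. Thus it is the $(+4)$-framing of $\mu$ that extends over $\wt\Delta$. Set
\[
W(J)=\big(X(J)\#\CPbar\big)-\nu(\wt\Delta).
\]
Its boundary is $(0,4)$-surgery on $J\cup\mu$, which is $S^3_{-1/4}(J)$ by a slam dunk. Clearly $b^+(W(J))=0$. The group $H_1(W(J))$ is generated by a meridian of $\wt\Delta$, and this bounds a punctured copy of the surface $F$.
\end{proof}

For homology spheres $Y$ and $Y'$, write $Y\to Y'$ if there is a connected cobordism from $Y$ to $Y'$ with $b_1=b^+=0$. We call such a cobordism \bit{negative definite}; torsion in $H_1$ is allowed. The relation $\to$ is transitive and compatible with connected sums. Let $\Sigma(K)$ denote the double branched cover of a knot $K$. The next lemma collects standard constructions. For earlier uses of (a) and (b) with instantons, see \cite{HK} and \cite{NST}.

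\begin{lemma}\label{cobordisms}\
\begin{enumerate}[\quad\rm(a)]
\item For $m\geq0$, there is a simply connected negative definite cobordism from $Y(J,m)$ to $Y(J,m+1)$.
\item If $J$ can be unknotted by changing negative crossings, then $Y(J,2m)\to\Sigma(\Wh_m(J))$.
\item If $X(K)$ embeds in the interior of a definite filling $W$, then $Y(K,m)\to\partial W$ for all $m\geq1$.
\item If, in the situation of {\rm(c)}, $K$ has Alexander polynomial $1$, then $\Sigma(K)\to\partial W\#\partial W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The manifold $Y(J,m)$ is $(-1)$-surgery on $m$ untwisted parallel copies of $J$. Attach a $(-1)$-framed $2$-handle along one more copy. This kills the longitude of $J$. It therefore kills the meridian, which is a power of the longitude in $\pi_1(Y(J,m))$ and normally generates that group. The intersection form is $\langle-1\rangle$.

(b) Applied to the plumbed Seifert surface, the Akbulut--Kirby algorithm \cite{AK} presents $\Sigma(\Wh_m(J))$ as $0$-surgery on $J\#J^r$ and $2m$-surgery on a meridian, where $J^r$ is the reverse of $J$. So $\Sigma(\Wh_m(J))=Y(J\#J^r,2m)$. The knot $J\#J^r$ is obtained from $J$ by changing positive crossings to negative ones. Each change is realized by a $(-1)$-framed $2$-handle attached along a circle that has linking number zero with the knot.

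(c) Take $m$ parallel copies of the core of the $2$-handle of $X(K)$, and blow up a point on each. The union of $B^4$ and neighborhoods of the resulting disks has boundary $Y(K,m)$. Its complement in $W\#m\CPbar$ is the required cobordism.

(d) The knot $K$ bounds a disk $\Delta$ in $W^\circ=W-\interior B^4$. The generator of $H_2(X(K))$ has square zero, so it vanishes in the definite lattice $H_2(W)$. Thus $\Delta$ is null-homologous and $H_1(W^\circ-\Delta)=\Z$. Let $Z$ be the double cover of $W^\circ$ branched along $\Delta$. Its boundary is $-\Sigma(K)\sqcup\partial W\sqcup\partial W$.

Let $t$ generate the deck group of the infinite cyclic cover of $W^\circ-\Delta$. By the Milnor exact sequence, $t-1$ is surjective on the mod $2$ first homology of this cover. So is $t^2-1=(t-1)^2$, and therefore $H_1(Z;\Z/2)=0$. Hence $b_1(Z)=0$ and $b_3(Z)=2$. From $\chi(Z)=2\chi(W^\circ)-1$ we get $b_2(Z)=2b_2(W)$. The signature of $K$ is zero and $\Delta$ is null-homologous, so the $G$-signature theorem gives $\sigma(Z)=2\sigma(W)=-b_2(Z)$. Thus $b^+(Z)=0$. Finally, remove a neighborhood of an arc joining the two copies of $\partial W$.
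\end{proof}

\section{Norms on instanton homology}\label{norms}

We next obstruct the relation $\to$ between large connected sums. Let $h$ be Fr\o yshov's instanton invariant \cite{Froyshov}. It is an integer-valued homomorphism on the homology cobordism group, and $Y\to Y'$ implies $h(Y)\leq h(Y')$. Daemi \cite{Daemi} and Nozaki--Sato--Taniguchi \cite{NST} refined it using the Chern--Simons filtration, and exploited the fact that a simply connected cobordism lowers this filtration strictly. We need a refinement with the same feature that also obeys an exact formula for connected sums. We obtain one by passing to valued fields. This idea is modeled on the concordance homomorphisms of Ozsv\'ath--Stipsicz--Szab\'o \cite{OSS} and Kronheimer--Mrowka \cite{KM}.

Give the field $\Q(T,U)$ the non-archimedean absolute value which is trivial on $\Q(T)$ and has $|U|=e$. Extend it to an algebraic closure $\F$.

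An \bit{$\cS$-complex} over $\F$ is a finite-dimensional $\Z/2$-graded complex $\wt C=C\oplus C[1]\oplus\F\theta$, with $\theta$ even, whose differential $\wt d$ and second operator $\chi$ have the first two forms below. A \bit{morphism} is an even chain map $f$ of the third form.
\[
\wt d=\begin{pmatrix}d&0&0\\ v&-d&\delta_2\\ \delta_1&0&0\end{pmatrix},\qquad
\chi=\begin{pmatrix}0&0&0\\ 1&0&0\\ 0&0&0\end{pmatrix},\qquad
f=\begin{pmatrix}f_0&0&0\\ *&f_0&*\\ *&0&1\end{pmatrix}.
\]
Our complexes are \bit{normed}. This means that $C$ has a basis whose elements $\alpha$ carry real numbers $\deg_I(\alpha)$. Both copies of $\alpha$ in $\wt C$ are given norm $e^{\deg_I(\alpha)}$, the vector $\theta$ is given norm $1$, and a linear combination of basis vectors has norm $\|\sum c_\alpha\alpha\|=\max|c_\alpha|\,\|\alpha\|$. A morphism of level $\delta$ in the sense of \cite{DS1} has operator norm at most $e^\delta$.

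We apply the singular instanton theory of Daemi and Scaduto to an unknot in a homology sphere $Y$, and extend its coefficient ring $\Z[U^{\pm1},T^{\pm1}]$ to $\F$. Here $\theta$ is the reducible flat connection. The basis of $C$ consists of the irreducible critical points of a perturbed Chern--Simons functional, and $\deg_I$ records their Chern--Simons values. We use the following results.

\begin{enumerate}[\quad(F1)]
\item A sequence of perturbations tending to zero gives normed $\cS$-complexes $\wt C_i(Y)$ and morphisms $\psi_i^j\colon\wt C_i(Y)\to\wt C_j(Y)$. These are homotopy equivalences, and $\|\psi_i^j\|\to1$ as $i,j\to\infty$. For $S^3$ one may take $\wt C_i=\F\theta$. See \cite[Section 7]{DS1} and \cite[Section 5]{DISST}.
\item A negative definite cobordism $Z$ from $Y$ to $Y'$ induces morphisms $f_i\colon\wt C_i(Y)\to\wt C_i(Y')$ with $\|f_i\|\to1$, commuting with the $\psi_i^j$ up to homotopy. See \cite[Section 2]{DS2} and \cite[Section 5]{DISST}.
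\item There are homotopy equivalences in both directions between $\wt C_i(Y\#Y')$ and the tensor product $\wt C_i(Y)\otimes\wt C_i(Y')$, with norms tending to $1$ \cite[Theorem 7.20]{DS1}.
\item The Fr\o yshov invariant of the $\cS$-complex $\wt C_i(Y)$, recalled below, equals $4h(Y)$ \cite[Theorem 7]{DS2}.
\end{enumerate}

All homotopies here are compatible with $\chi$. In (F2), the singular locus is the trivial annulus in a neighborhood of an arc joining the two ends of $Z$. The minimal reducibles are flat and have index $-1$, and their count is $|H_1(Z;\Z)|$. We have divided the usual cobordism map by this integer, whose absolute value in $\F$ is $1$.

We also need the usual energy gap; compare \cite{Daemi,NST}.

\begin{lemma}\label{gap}
If the cobordism in {\rm(F2)} is simply connected, then there is an $\varepsilon>0$ such that, for all large $i$, the restriction of $f_i$ to $C\oplus C[1]$ has norm at most $e^{-\varepsilon}$.
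\end{lemma}

\begin{proof}
The matrix entries of this restriction count perturbed instantons whose limit at the incoming end is irreducible. Each one lowers $\deg_I$ by its normalized energy, up to an error that tends to zero with the perturbations. If the lemma fails, there is a sequence of such instantons whose energies and perturbations tend to zero. By Uhlenbeck compactness, a subsequence converges on compact sets to a flat singular connection. The complement of the annulus has fundamental group $\Z$, so the limit is reducible. Moreover, all slices along the incoming end become uniformly close to the set of flat connections. Since $\theta$ is isolated in that set, these slices all stay close to $\theta$. But $\theta$ is non-degenerate, so it has a neighborhood containing no other critical point of any sufficiently small perturbation. This contradicts the irreducibility of the limits.
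\end{proof}

Let $\wt C$ be a normed $\cS$-complex. Its \bit{equivariant complex} is $\wt C[x]$, with differential $\partial=x\chi-\wt d$. We also use $\wt C(x)=\wt C\otimes\F(x)$, in which the component $x-v\colon C\to C[1]$ of $\partial$ is invertible. Cancelling this component shows that the homology of $\wt C(x)$ is one-dimensional. It is generated by the cycle $\iota$, and identified with $\F(x)$ by the chain map $\pi$, where
\[
\iota=\big((x-v)^{-1}\delta_2(1),\,0,\,1\big),\qquad \pi(\alpha,\beta,c)=c+\delta_1(x-v)^{-1}\beta .
\]
The cycles of $\wt C[x]$ are sent by $\pi$ onto a non-zero finitely generated $\F[x]$-submodule of $\F(x)$. This submodule has a unique generator $g$ that is \bit{monic}, meaning a quotient of monic polynomials. The \bit{Fr\o yshov invariant} of $\wt C$ is $-\deg g$; see \cite[Section 4]{DS1}.

A morphism $f\colon\wt C\to\wt C'$ acts on $\F(x)$ as multiplication by $\pi'(f\iota)$. The formulas above show that this function has value $1$ at $x=\infty$. Since $f$ also preserves polynomial cycles,
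\begin{equation}\label{monic}
f_*(g)=q\,g'\quad\text{for a monic polynomial $q$ of degree } \deg g-\deg g'.
\end{equation}
In particular, $f_*(g)=g'$ when the two Fr\o yshov invariants agree.

A \bit{disk in $\F$} is a set $D=D(a,\rho)=\{b\in\F:|b-a|\leq\rho\}$ with $\rho>0$. It determines the Gauss absolute value on $\F(x)$, given on polynomials by
\[
\Big|\sum c_n(x-a)^n\Big|_D=\max_n|c_n|\rho^n .
\]
Measuring coefficients with $|\cdot|_D$ extends the norm of $\wt C$ to a norm $\|\cdot\|_D$ on $\wt C(x)$. This does not change the operator norms of morphisms. Define
\[
N_{\wt C}(D)=\inf\big\{\|z\|_D \;:\; z\in\wt C(x),\ \partial z=0,\ \pi(z)=g\big\}.
\]

\begin{lemma}\label{linear}
This infimum is attained and positive, and $N_{\wt C}(D(a,\rho))$ is continuous in $\rho$. Moreover $N_{\wt C\otimes\wt C'}=N_{\wt C}\,N_{\wt C'}$.
\end{lemma}

\begin{proof}
Fix $D$. Call a direct sum \emph{orthogonal} if the norm of every vector is the maximum of the norms of its components. Gaussian elimination, always pivoting on a term of largest norm, shows that every subspace has an orthogonal basis and an orthogonal complement spanned by standard basis vectors. Apply this first to the space $B$ of boundaries, and then to the line of cycles in its complement. We get a graded orthogonal decomposition
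\[
\wt C(x)=B\oplus\F(x)z\oplus B'
\]
in which $z$ is an even cycle with $\pi(z)=g$. So $N_{\wt C}(D)=\|z\|_D>0$. For any basis $b_1,\dots,b_r$ of $B$ and any cycle $z_0$ with $\pi(z_0)=g$, it follows that
\[
N_{\wt C}(D)=\|b_1\wedge\dots\wedge b_r\wedge z_0\|_D\,\big/\,\|b_1\wedge\dots\wedge b_r\|_D .
\]
These vectors can be chosen independently of $D$, which proves continuity.

Let $\zeta$ be the functional that vanishes on $B\oplus B'$ and has $\zeta(z)=1$. Its norm is $\|z\|_D^{-1}$. Choose $z'$ and $\zeta'$ in the same way for $\wt C'$. The equivariant complex of $\wt C\otimes\wt C'$ is $\wt C[x]\otimes_{\F[x]}\wt C'[x]$. By the K\"unneth theorem, the class of $z\otimes z'$ generates its homology modulo torsion. This generator is the monic one, since it is $gg'$ times the class of the cycle $\iota\otimes\iota'$, whose value at $x=\infty$ is $\theta\otimes\theta'$. The cycle $z\otimes z'$ has norm $\|z\|_D\|z'\|_D$. No homologous cycle has smaller norm, because $\zeta\otimes\zeta'$ takes the value $1$ on all of them and has norm $\|z\|_D^{-1}\|z'\|_D^{-1}$.
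\end{proof}

By (F1) and \eqref{monic}, the functions $\log N_{\wt C_i(Y)}$ converge uniformly on the set of all disks. We may therefore define a positive function
\[
N_Y(D)=\lim_{i\to\infty}N_{\wt C_i(Y)}(D).
\]

\begin{proposition}\label{properties}\
\begin{enumerate}[\quad\rm(a)]
\item $N_{S^3}=1$ and $N_{Y\#Y'}=N_Y\,N_{Y'}$.
\item If $Y\to Y'$, there is a monic polynomial $q$ of degree $4h(Y')-4h(Y)$ such that
\[
|q|_D\,N_{Y'}(D)\leq N_Y(D)\quad\text{for every disk }D.
\]
In particular, $N_{Y'}\leq N_Y$ if $h(Y)=h(Y')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from (F1), (F3), \eqref{monic} and Lemma \ref{linear}. For (b), apply \eqref{monic} to the morphisms $f_i$ of (F2). The polynomial $q$ has the stated degree by (F4). It is independent of $i$, because the $f_i$ commute with the $\psi_i^j$ on homology. A cycle representing $g$ is sent to a cycle representing $qg'$, so $|q|_DN_{\wt C_i(Y')}(D)\leq\|f_i\|\,N_{\wt C_i(Y)}(D)$. Let $i\to\infty$.
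\end{proof}

The next proposition is the key step. It finds disks on which, after a normalization, $Y$ is indistinguishable from $S^3$ while $Y'$ is not.

\begin{proposition}\label{separate}
Suppose that $S^3\to Y$, that there is a simply connected negative definite cobordism from $Y$ to $Y'$, and that $h(Y)=h(Y')>0$. Then there are a monic polynomial $p$ of degree $4h(Y)$, a number $\kappa<1$, and a finite set $\mathcal D$ of disks covering the roots of $p$, such that
\[
|p|_D\,N_Y(D)=1\quad\text{and}\quad |p|_D\,N_{Y'}(D)=\kappa\qquad\text{for all }D\in\mathcal D .
\]
\end{proposition}

\begin{proof}
Write $g_i$ and $g_i'$ for the monic generators associated to $\wt C_i(Y)$ and $\wt C_i(Y')$. Let $c_i\in\wt C_i(Y)$ be the image of $\theta$ under the morphism induced by a negative definite cobordism from $S^3$ to $Y$. It is a cycle in the equivariant complex, its $\theta$-coefficient is $1$, and $\|c_i\|\to1$. As in the last proof, $\pi(c_i)=p\,g_i$ for a monic polynomial $p$ of degree $4h(Y)$ that is independent of $i$, and $|p|_DN_Y(D)\leq1$ for all $D$.

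Let $f_i$ be the morphisms induced by the simply connected cobordism. Take $\varepsilon$ as in Lemma \ref{gap}, and put $\kappa=e^{-\varepsilon}$. We claim that
\begin{equation}\label{jump}
|p|_DN_Y(D)<1\quad\Longrightarrow\quad|p|_DN_{Y'}(D)<\kappa .
\end{equation}
Assume the left side. Choose cycles $z_i$ of least norm with $\pi(z_i)=pg_i$, so that $\|z_i\|_D\to|p|_DN_Y(D)$. For large $i$, the $\theta$-coefficient $b_i\in\F(x)$ of $z_i$ satisfies $|b_i|_D\leq\|z_i\|_D<1$, and hence $|1-b_i|_D=1$. Consider
\[
y_i=\frac{z_i-b_ic_i}{1-b_i}.
\]
This is a cycle with $\pi(y_i)=pg_i$ and $\|y_i\|_D\leq\|c_i\|\,\|z_i\|_D$, and its $\theta$-coefficient is zero. By Lemma \ref{gap}, we have $\|f_iy_i\|_D\leq\kappa\|y_i\|_D$. By \eqref{monic}, the cycle $f_iy_i$ represents $pg_i'$. Letting $i\to\infty$ gives $|p|_DN_{Y'}(D)\leq\kappa\,|p|_DN_Y(D)<\kappa$, which proves \eqref{jump}.

Now fix a root $a$ of $p$, let $D=D(a,\rho)$, and put $u_i(\rho)=|p|_DN_{\wt C_i(Y')}(D)$. As $\rho\to0$, we have $|p|_D\to0$. The other factor stays bounded, because $g_i'$ is represented by a polynomial cycle. So $u_i(\rho)\to0$. For large $\rho$, the functional $\pi$ has norm $1$, since all of its coefficients except that of $\theta$ vanish at infinity. Also $|pg'_i|_D=1$ for large $\rho$, since $pg'_i$ is monic of degree zero. Thus $u_i(\rho)\geq1$ for large $\rho$.

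The continuous functions $\log u_i$ converge uniformly. So $\rho\mapsto|p|_DN_{Y'}(D)$ is continuous, tends to $0$ as $\rho\to0$, and has lower limit at least $1$ as $\rho\to\infty$. It therefore takes the value $\kappa$. On a disk where it does, \eqref{jump} forces $|p|_DN_Y(D)=1$. Let $\mathcal D$ consist of one such disk for each root.
\end{proof}

We have no control over the roots of the polynomial $q$ in Proposition \ref{properties}(b). The following case of the non-archimedean maximum principle makes up for this.

\begin{lemma}\label{maximum}
Let $P,Q\in\F[x]$ be monic of the same positive degree, and let $\mathcal D$ be a finite set of disks covering the roots of $P$. Then $|Q|_D\geq|P|_D$ for some $D\in\mathcal D$.
\end{lemma}

\begin{proof}
Any two disks are nested or disjoint, so after discarding some we may assume that those in $\mathcal D$ are disjoint. By the theory of Newton polygons, the number of roots of a non-zero polynomial $\sum c_n(x-a)^n$ in $D(a,\rho)$ is the largest $n$ that maximizes $|c_n|\rho^n$. Suppose that $|Q|_D<|P|_D$ for all $D\in\mathcal D$. Then $P-Q$ is non-zero and has as many roots as $P$ in each of these disks. This is impossible, since $\deg(P-Q)<\deg P$.
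\end{proof}

\section{Main theorem}\label{main}

Before the proof, we recall how exotic $\R^4$'s have been distinguished previously. Gompf \cite{Gompf} found an infinite family using end sums, and Taubes \cite{Taubes} found an uncountable one using gauge theory on periodic ends. DeMichelis and Freedman \cite{DF} found uncountably many inside the standard $\R^4$. More recently, Eli--Hom--Lidman \cite{EHL} and Eli--Wan \cite{EW} have used end Floer homology to distinguish exotic $\R^4$'s built from slice disk complements. None of these arguments produces uncountably many different sets of slice knots. Among closed manifolds, Manolescu--Marengon--Piccirillo \cite{MMP} showed that the knots bounding null-homologous disks can distinguish an exotic pair.

\begin{remark}
Integer-valued obstructions, such as Taylor's invariant \cite{Taylor}, can show that a sufficiently complicated knot is not slice in a given exotic $\R^4$. But they take only countably many values, and so cannot recover the set $I$. Our obstruction is chosen afresh for each $j$, in such a way that all of the later summands are invisible to it. The price is that the multiplicities $k_j$ below are not explicit.
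\end{remark}

\smallskip
\noindent\emph{Proof of Main Theorem.} Let $J_0$ be the left-handed trefoil, and set
\[
J_{n+1}=\Wh_1(J_n),\qquad A_n=Y(J_n,4),\qquad B_n=Y(J_n,6).
\]
Each $J_n$ is unknotted by changing one negative crossing. By Rudolph \cite{Rudolph}, its mirror is quasipositive and not slice. Every quasipositive knot $K$ that is not slice has $h(S^3_1(K))<0$, by \cite[Corollary 1.2 and Theorem 1.5]{DISST} or by \cite{BS}. Therefore $h(Y(J_n,1))>0$.

By Lemma \ref{blowup}, the trace $X(J_n)$ embeds in the definite filling $W(J_{n-1})$, whose boundary is $A_{n-1}$. So parts (a) and (c) of Lemma \ref{cobordisms} give
\begin{equation}\label{tower}
S^3\to Y(J_n,1)\to A_n\to B_n\to A_{n-1}\qquad(n\geq1),
\end{equation}
and the cobordism from $A_n$ to $B_n$ is simply connected. In particular $0<h(A_n)\leq h(B_n)\leq h(A_{n-1})$, so these integers are eventually constant. Discard finitely many of the $J_n$ and renumber, so that
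\[
h(A_n)=h(B_n)=h_0>0\qquad\text{for all }n\geq0 .
\]

\emph{The knots and the manifolds.} For $j\geq1$, let $L_j=\Wh_3(J_j)$. Lemmas \ref{ball} and \ref{blowup} give a manifold $R_j$ homeomorphic to $\R^4$ with
\begin{equation}\label{nest}
X(L_j)\subset R_j\subset X(J_j)\subset W(J_{j-1}),
\end{equation}
while Lemma \ref{cobordisms}(b) gives
\begin{equation}\label{source}
B_j\to\Sigma(L_j).
\end{equation}

Apply Proposition \ref{separate} to $Y=A_j$ and $Y'=B_j$, obtaining $p_j$, $\kappa_j$ and $\mathcal D_j$. Choose positive integers $k_1,k_2,\dots$ inductively, with $k_j$ so large that
\begin{equation}\label{choice}
\kappa_j^{\,k_j}<\prod_{1\leq i<j}\min\big\{1,\ |p_j|_D\,N_{A_{i-1}}(D)\big\}^{2k_i}\qquad\text{for all }D\in\mathcal D_j .
\end{equation}
This is possible because $\kappa_j<1$, the right side is positive, and $\mathcal D_j$ is finite. Let $K_j$ be the connected sum of $k_j$ copies of $L_j$. Its Alexander polynomial is $1$.

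Let $R_I$ be the end sum of the standard $\R^4$ with $k_i$ copies of $R_i$ for each $i\in I$. It is homeomorphic to $\R^4$; see \cite[Appendix]{Gompf}. If $j\in I$, then $R_I$ contains $k_j$ disjoint copies of $X(L_j)$. Joining their $0$-handles by tubes and banding their core disks together shows that $K_j$ is slice in $R_I$.

\emph{The obstruction.} Suppose that $j\notin I$ but $X(K_j)$ embeds in $R_I$. By compactness, it embeds in $R_{I'}$ for some finite subset $I'\subset I$. A finite end sum is an open subset of the corresponding connected sum, namely the complement of finitely many properly embedded lines. So by \eqref{nest}, the trace $X(K_j)$ embeds in the interior connected sum of $B^4$ with $k_i$ copies of $W(J_{i-1})$ for each $i\in I'$. Connect the boundary components by drilling out arcs that miss $X(K_j)$. The result is a definite filling $W$ containing $X(K_j)$, whose boundary is the connected sum of $k_i$ copies of $A_{i-1}$ for each $i\in I'$.

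Abbreviate $k=k_j$ and $p=p_j$, and let $M=2\sum_{i\in I'}k_i$. By \eqref{source} and Lemma \ref{cobordisms}(d),
\[
\#^kB_j\ \to\ \Sigma(K_j)\ \to\ \partial W\#\partial W .
\]
Proposition \ref{properties} provides a monic polynomial $q$ of degree $4h_0(M-k)$ such that
\[
|q|_D\prod_{i\in I'}N_{A_{i-1}}(D)^{2k_i}\leq N_{B_j}(D)^k\qquad\text{for every disk }D .
\]
The monic polynomials $qp^k$ and $p^M$ have the same positive degree. By Lemma \ref{maximum}, there is a disk $D\in\mathcal D_j$ with $|p|_D^M\leq|q|_D|p|_D^k$. On this disk,
\begin{equation}\label{final}
\prod_{i\in I'}\big(|p|_D\,N_{A_{i-1}}(D)\big)^{2k_i}\ \leq\ \big(|p|_D\,N_{B_j}(D)\big)^k\ =\ \kappa_j^{\,k}.
\end{equation}

If $i>j$, then $A_{i-1}\to A_j$ by \eqref{tower}, and these two manifolds have the same invariant $h$. Proposition \ref{properties}(b) then gives
\[
|p|_D\,N_{A_{i-1}}(D)\geq|p|_D\,N_{A_j}(D)=1 .
\]
There is no factor with $i=j$ in \eqref{final}, since $j\notin I'$. So the left side of \eqref{final} is at least the right side of \eqref{choice}. This contradiction shows that $K_j$ is not slice in $R_I$. \qed

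\begin{corollary}\label{chain}
Let $J_n$ be the $n$-fold iterated negative untwisted Whitehead double of the left-handed trefoil. Then $\cR(J_n)\subsetneq\cR(J_{n+2})$ for all sufficiently large $n$.
\end{corollary}

\begin{proof}
The inclusion holds because $X(J_{n+2})$ embeds in $X(J_n)$. Lemmas \ref{ball} and \ref{blowup} give a manifold $R$ homeomorphic to $\R^4$ with $X(J_{n+2})\subset R\subset X(J_{n+1})\subset W(J_n)$. If $J_n$ were slice in $R$, then $B_n\to A_n$ by Lemma \ref{cobordisms}(c). For large $n$ we have $h(A_n)=h(B_n)>0$, so Proposition \ref{properties}(b) would give $N_{A_n}\leq N_{B_n}$. This contradicts Proposition \ref{separate}.
\end{proof}

\end{document}
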